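\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\title{On the diffusion exponent of the critical almost Mathieu operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\let\Im\undefined
\DeclareMathOperator{\Im}{Im}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dist}[1]{\|#1\|_{\mathbb T}}
\newcommand{\HS}{{\mathfrak S^2}}

\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
We prove that the phase-averaged mean square displacement of the critical almost Mathieu operator grows, in time average, as $T^{1+o(1)}$ for almost every frequency, including the golden mean and all other algebraic irrationals. Thus the diffusion exponent exists and equals $1/2$. The arithmetic condition is optimal: the upper exponent equals $1/2$ exactly for frequencies of Roth type, and it equals $1$ exactly for Liouville frequencies.
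\end{abstract}

\section{Introduction}

Wave packets of the almost Mathieu operator with Diophantine frequency move ballistically below the critical coupling and, for typical phases, stay localised above it \cite{ZhangZhao, GerminetJitomirskaya}. At the critical coupling numerical experiments \cite{HiramotoAbe, GKP, WilkinsonAustin} have shown an approximately linear growth of the mean square displacement. This raised the question whether the motion is diffusive, i.e.\ whether the exponent governing the second moment is exactly $1/2$.

The operator in question, also called the Harper operator, acts in $\ell^2(\mathbb Z)$ by
\begin{align}\label{Harper}
 (H_\theta\psi)(n) :=\psi(n+1) +\psi(n-1) +2\cos(2\pi\alpha n +\theta)\psi(n).
\end{align}
The frequency $\alpha$ is irrational throughout. We put
\begin{align*}
 M_\theta(t) :=\sum_{n\in\mathbb Z}n^2\big|\langle\delta_n, \ee^{-\ii tH_\theta}\delta_0\rangle\big|^2, \qquad M(t) :=\frac1{2\pi}\int_0^{2\pi}M_\theta(t)\dd\theta.
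\end{align*}
With the time average $\langle f\rangle(T) :=\frac2T\int_0^\infty\ee^{-2t/T}f(t)\dd t$, the lower and upper diffusion exponents are
\begin{align*}
 \beta^- :=\liminf_{T\to\infty}\frac{\ln\langle M\rangle(T)}{2\ln T}, \qquad \beta^+ :=\limsup_{T\to\infty}\frac{\ln\langle M\rangle(T)}{2\ln T}.
\end{align*}

The spectrum of \eqref{Harper} has measure zero \cite{Last1994, AvilaKrikorian} and is purely singular continuous \cite{Jitomirskaya}, but this does not determine the exponents. The value $1/2$ is suggested by the scaling of the total bandwidth found by Thouless \cite{Thouless}, combined with multifractal heuristics \cite{Piechon, RuedingerPiechon}. The closest rigorous result is due to Bellissard, Guarneri and Schulz-Baldes \cite{BGS}. Under a Diophantine condition they bound the phase-averaged exponents from below by generalised dimensions of the density of states; these dimensions are not determined there. For frequencies admitting exponentially good rational approximations, quasi-ballistic motion is proved in \cite{JitomirskayaZhang}. We are not aware of an earlier determination of $\beta^\pm$ for any Diophantine frequency.

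Let $1 =q_0 \leqslant q_1 <q_2 <\dots$ be the denominators of the convergents of $\alpha$, and let
\begin{align*}
 \tau :=\limsup_{k\to\infty}\frac{\ln q_{k+1}}{\ln q_k}\in[1, \infty].
\end{align*}
The numbers with $\tau =1$ are said to be of Roth type. They have full measure and, by Roth's theorem, include all algebraic irrationals. The numbers with $\tau =\infty$ are the Liouville numbers. Theorem \ref{t: exponents} distinguishes three regimes:
\begin{enumerate}
 \item[I.] If $\tau =1$, the motion is diffusive: $\beta^- =\beta^+ =1/2$.
 \item[II.] If $1 <\tau <\infty$, it is superdiffusive along a sequence of times, but subballistic: $1/2 <\beta^+ <1$.
 \item[III.] If $\tau =\infty$, it is quasi-ballistic: $\beta^+ =1$.
\end{enumerate}
Table 1 gives the precise information.

\begin{center}
\begin{tabular}{c|ccc}
 & $\tau =1$ & $1 <\tau <\infty$ & $\tau =\infty$\\ \hline
 \rule{0pt}{12pt}$\beta^+$ & $1/2$ & between $\frac\tau{\tau+1}$ and $1 -\frac1{2\tau}$ & $1$\\
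 \rule{0pt}{12pt}$\beta^-$ & $1/2$ & at least $1/3$ & at least $1/3$
\end{tabular}\\ \medskip
Table 1
\end{center}

Our bounds determine the exponent but not a diffusion constant: even for the golden mean they differ by a power of $\ln T$. The lower bounds concern the average over the phase, whereas the upper bounds on the exponents also hold for almost every individual phase.

We work in the chiral gauge \cite{MandelshtamZhitomirskaya, WiegmannZabrodin}, in which \eqref{Harper} is replaced by a Jacobi matrix with hopping amplitudes $2\sin\pi(x +n\alpha)$. Jitomirskaya and Krasovsky \cite{JitomirskayaKrasovsky} used the zeros of these amplitudes to prove that the Hausdorff dimension of the spectrum is at most $1/2$. Here the weak bonds play two roles. They limit the flow of probability, which gives the upper bound of Theorem \ref{t: upper}. On the other hand, the two half-lines joined by a weak bond are almost mirror images of each other. Tunnelling between them is therefore resonant, which gives the lower bound of Theorem \ref{t: lower}. Theorem \ref{t: all frequencies} rests on an explicit almost conserved operator, which is used in the manner of Mazur \cite{Mazur} and Prosen \cite{Prosen}.

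Section 2 contains the precise statements. Sections 3 to 6 are devoted to their proofs.

\paragraph{Notation.} By $c$ and $C$ we denote positive absolute constants, which may change from line to line; $c_\alpha$ and $C_\alpha$ may depend on $\alpha$. The distance from $x$ to $\mathbb Z$ is $\dist x$, and $\mathbb T :=\mathbb R/\mathbb Z$. The trace class and the Hilbert--Schmidt class are $\mathfrak S^1$ and $\mathfrak S^2$.

\section{Main results}

\subsection{Upper bound on the mean square displacement}

\begin{thm}\label{t: upper}
For all $t \geqslant 1$ we have
\begin{align}\label{upper}
 M(t) \leqslant Ct\sum_{k:\, q_k \leqslant 30t}\frac{\min\{q_{k+1}, 30t\}}{q_k}.
\end{align}
\end{thm}

\subsection{Diffusive lower bound}

For $s \geqslant 1$ let
\begin{align*}
 \mathcal A(s) :=\sum_{k:\, q_k \leqslant s}\frac{q_{k+1}}{q_k}.
\end{align*}
If $\alpha$ is of Roth type, then $\mathcal A(s) =s^{o(1)}$ and the next theorem applies to all large $T$.

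\begin{thm}\label{t: lower}
There is an absolute constant $T_0$ such that for every $T \geqslant T_0$ with $\mathcal A(T^2) \leqslant T^{1/2}$ we have
\begin{align}\label{lower}
 \langle M\rangle(T) \geqslant \frac{cT}{\mathcal A(T^2)^3\ln^5T}.
\end{align}
\end{thm}

\subsection{Lower bounds for arbitrary frequencies}

Part a) below shows that the quotients $q_{k+1}/q_k$ cannot be removed from \eqref{upper}.

\begin{thm}\label{t: all frequencies}\
\begin{enumerate}
 \item[a)] For every $k \geqslant 0$
\begin{align}\label{large quotient}
 1 +\sup_{0 <t \leqslant q_kq_{k+1}}\frac{M(t)}t \geqslant \frac{c\,q_{k+1}}{q_k\ln^4(2q_{k+1})}.
\end{align}
 \item[b)] For every $T \geqslant 1$ we have $\langle M\rangle(T) \geqslant cT^{2/3}$.
\end{enumerate}
\end{thm}

\subsection{Application to the diffusion exponents}

\begin{thm}\label{t: exponents}
For every irrational $\alpha$ we have $\beta^- \geqslant 1/3$. Moreover:
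\begin{enumerate}
 \item[\emph{I.}] If $\tau =1$, then $\beta^- =\beta^+ =1/2$. If the quotients $q_{k+1}/q_k$ are bounded, then for large $T$
\begin{align}\label{bounded type}
 c_\alpha T\ln^{-8}T \leqslant \langle M\rangle(T) \leqslant C_\alpha T\ln T.
\end{align}
 \item[\emph{II.}] If $1 <\tau <\infty$, then $\tau/(\tau +1) \leqslant \beta^+ \leqslant 1 -1/(2\tau)$.
 \item[\emph{III.}] If $\tau =\infty$, then $\beta^+ =1$.
\end{enumerate}
\end{thm}

\begin{cor}\label{c: phases}\
\begin{enumerate}
 \item For almost every $\theta$ we have $\langle M_\theta\rangle(T) \leqslant T^{2\beta^+ +o(1)}$. In particular, for frequencies of Roth type the motion is at most diffusive for almost every phase.
 \item For the Hofstadter Hamiltonian on $\mathbb Z^2$ with flux $2\pi\alpha$ per plaquette, the mean square displacement of a particle starting at a lattice site equals $2M(t)$. Hence Theorem \ref{t: exponents} applies to it without any averaging over a parameter.
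\end{enumerate}
\end{cor}

\section{Proof of Theorem \ref{t: upper}}

We use the following standard properties of continued fractions \cite{Khinchin}. The convergents $p_k/q_k$ satisfy $q_{k+2} \geqslant 2q_k$ and
\begin{align}\label{continued fractions}
 |q_k\alpha -p_k| <\frac1{q_{k+1}}, \qquad \dist{n\alpha} >\frac1{2q_{k}}\quad\text{for }0 <n <q_{k}.
\end{align}

For $x\in\mathbb R$ let $J_x$ be the Jacobi matrix in $\ell^2(\mathbb Z)$ given by
\begin{align*}
 (J_x\psi)(n) :=b_n\psi(n+1) +b_{n-1}\psi(n-1), \qquad b_n =b_n(x) :=2\sin\pi(x +n\alpha).
\end{align*}
We refer to the pair $\{n, n+1\}$ as the bond $n$. A shift by one site turns $J_x$ into $J_{x+\alpha}$, and conjugation with $(-1)^n$ turns $J_x$ into $J_{x+1} =-J_x$. Hence the functions
\begin{align*}
 w_d(x, t) :=\big|\langle\delta_d, \ee^{\ii tJ_x}\delta_0\rangle\big|^2 \quad\text{and}\quad \big\|\partial_x\ee^{\ii tJ_x}\delta_0\big\|^2
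\end{align*}
have period one in $x$. Let $W_d(t) :=\int_0^1w_d(x, t)\dd x$. Since our operators are real, $M$ and $w_d$ are even in $t$. Since the commutator of $H_\theta$ with the position operator has norm $2$, we have
\begin{align}\label{ballistic}
 M(t) \leqslant 4t^2.
\end{align}

\begin{lem}\label{l: chiral}
For all $t\in\mathbb R$ we have $W_{-d}(t) =W_d(t)$ and
\begin{align}\label{two formulae}
 M(t) =\sum_{d \geqslant 1}d^2W_d(t) =\frac1{2\pi^2}\int_0^1\big\|\partial_x\ee^{\ii tJ_x}\delta_0\big\|^2\dd x.
\end{align}
\end{lem}

\begin{proof}
Let $U$ and $V$ be unitary with $VU =\ee^{2\pi\ii\alpha}UV$. Expanding the exponential and reordering the factors we obtain
\begin{align}\label{expansion}
 \ee^{\ii t(U +U^* +V +V^*)} =\sum_{j, k\in\mathbb Z}c_{jk}(t)U^jV^k.
\end{align}
The coefficients decay exponentially in $|j| +|k|$ and are the same for all such pairs $U$, $V$.

The choice $U\delta_n :=\delta_{n+1}$, $V\delta_n :=\ee^{\ii(2\pi\alpha n +\theta)}\delta_n$ gives $H_\theta$, and $U^jV^k\delta_0 =\ee^{\ii k\theta}\delta_j$. Thus $M =\sum j^2|c_{jk}|^2$. The pair $(V, U^*)$ satisfies the same commutation relation and gives the same operator. Comparing coefficients we find $|c_{-k, j}| =|c_{jk}|$, so that
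\begin{align}\label{rotation}
 \sum(j \pm k)^2|c_{jk}|^2 =\sum(j^2 +k^2)|c_{jk}|^2 =2M.
\end{align}

The choice $U\delta_n :=\ii\ee^{-\pi\ii(x +n\alpha)}\delta_{n+1}$, $V\delta_n :=-\ii\ee^{\pi\ii(x +n\alpha)}\delta_{n+1}$ gives $J_x$. Now $U^jV^k\delta_0$ equals $\ee^{\pi\ii(k-j)x}\delta_{j+k}$ up to a unimodular factor independent of $x$. These functions are orthonormal in $\mathsf L^2\big((0, 1), \ell^2(\mathbb Z)\big)$. Hence \eqref{rotation} yields $\sum_{d\in\mathbb Z}d^2W_d =2M$ and the second formula in \eqref{two formulae}. Finally, the matrix of $\ee^{\ii tJ_x}$ is symmetric, so $w_{-d}(x, t) =w_d(x -d\alpha, t)$ and $W_{-d} =W_d$.
\end{proof}

Let $\Pi_+$ and $\Pi_-$ be the projections onto the sites $n \geqslant 1$ and $n \leqslant 0$. The total probability transferred across the bond $0$ is
\begin{align}\label{F}
 F_x(t) :=\big\|\Pi_-\ee^{\ii tJ_x}\Pi_+\big\|_\HS^2 =\sum_{d \geqslant 1}\sum_{n =0}^{d-1}w_d(x -n\alpha, t).
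\end{align}
Here $d$ is the distance between the two sites of a matrix element. For a measurable set $\mathcal E\subset\mathbb T$ it follows that
\begin{align}\label{counting}
 \int_{\mathcal E}F_x(t)\dd x =\sum_{d \geqslant 1}\int_0^1w_d(y, t)\,\#\{0 \leqslant n <d: y +n\alpha\in\mathcal E\}\dd y.
\end{align}

\begin{lem}\label{l: cutting}
Let $J_x^{(n)}$ be obtained from $J_x$ by replacing $b_n$ with zero. Then
\begin{align}\label{cutting}
 \big\|\ee^{\ii tJ_x} -\ee^{\ii tJ_x^{(n)}}\big\|_\HS^2 \leqslant 8\pi|t|\,\dist{x +n\alpha}.
\end{align}
In particular, $F_x(t) \leqslant 8\pi|t|\,\dist x$.
\end{lem}

\begin{proof}
The operator norm of the difference in \eqref{cutting} is at most $2$. By Duhamel's formula its trace norm is at most $2|t||b_n| \leqslant 4\pi|t|\,\dist{x +n\alpha}$. The product of these bounds gives \eqref{cutting}. The last claim follows because $J_x^{(0)}$ commutes with $\Pi_\pm$.
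\end{proof}

\begin{proof}[Proof of Theorem \ref{t: upper}]
Let $q :=q_k$ and $\mathcal E :=\{x\in\mathbb T: \dist x \leqslant 2/q\}$. By \eqref{continued fractions} we have $|n\alpha -np_k/q| <1/q$ for $0 \leqslant n <q$. Hence any $q$ consecutive points of an orbit $y +n\alpha$ include a point of $\mathcal E$. By \eqref{counting} and Lemma \ref{l: cutting},
\begin{align*}
 \sum_{d \geqslant 1}\lfloor d/q\rfloor W_d(t) \leqslant 8\pi t\int_{\mathcal E}\dist x\dd x \leqslant \frac{32\pi t}{q^2}.
\end{align*}
Therefore $\sum_{d \geqslant q_k}dW_d(t) \leqslant 64\pi t/q_k$, and the terms with $q_k \leqslant d <q_{k+1}$ and $d \leqslant 30t$ contribute at most $64\pi t\min\{q_{k+1}, 30t\}/q_k$ to the sum in \eqref{two formulae}.

For $d >30t$ the bound $\|J_x\| \leqslant 4$ gives
\begin{align*}
 w_d(x, t)^{1/2} \leqslant \sum_{n \geqslant d}\frac{(4t)^n}{n!} \leqslant \sum_{n \geqslant d}\Big(\frac{4\ee t}n\Big)^n \leqslant 2^{1-d}.
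\end{align*}
These terms contribute at most $C$, and \eqref{upper} follows.
\end{proof}

\section{Proof of Theorem \ref{t: lower}}

We estimate the integral of $\langle F_x\rangle(T)$ over a short interval $0 \leqslant x \leqslant h$ from both sides. We begin with the estimate from above.

For $0 <h \leqslant 1/4$ let $\ell$ be the smallest positive integer with $\dist{\ell\alpha} \leqslant h$, and let $\Pi$ be the projection onto the sites $1, \dots, \ell$.

\begin{lem}\label{l: local comparison}
For $|x| \leqslant h$ and $t\in\mathbb R$ we have
\begin{align}
 \big\|\ee^{\ii tJ_x^{(0)}}\Pi -\Pi\ee^{\ii tJ_0}\big\|_\HS^2 &\leqslant Ch\big(|t| +M(t)\big),\label{intertwining}\\
 \int_0^hF_y(t)\dd y &\leqslant Ch^2\mathcal A(1/h)^2M(t).\label{Hardy}
\end{align}
\end{lem}

\begin{proof}
By the definition of $\ell$, the translates of an arc of length at most $h$ by $\alpha, 2\alpha, \dots, \ell\alpha$ are pairwise disjoint. In particular, $\ell \leqslant 1/h$. The Schwarz inequality and \eqref{two formulae} give
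\begin{align}\label{local HS}
 \big\|(\ee^{\ii tJ_x} -\ee^{\ii tJ_0})\Pi\big\|_\HS^2 \leqslant h\sum_{n =1}^\ell\bigg|\int_0^x\big\|\partial_y\ee^{\ii tJ_{y +n\alpha}}\delta_0\big\|^2\dd y\bigg| \leqslant 2\pi^2hM(t).
\end{align}
Since $b_0(0) =0$, the operator $J_0^{(\ell)}$ commutes with $\Pi$. Thus Lemma \ref{l: cutting} implies $\|[\ee^{\ii tJ_0}, \Pi]\|_\HS^2 \leqslant 32\pi h|t|$. Combining this with \eqref{local HS} and with \eqref{cutting} for $n =0$ we obtain \eqref{intertwining}.

Since $\Pi_-\ee^{\ii tJ_0}\Pi =0$, estimate \eqref{local HS} also gives $\|\Pi_-\ee^{\ii tJ_y}\Pi\|_\HS^2 \leqslant 2\pi^2hM(t)$ for $0 \leqslant y \leqslant h$. All the remaining matrix elements in \eqref{F} have $d >\ell$. For these $d$ and $\mathcal E :=[0, h]$, the cardinality in \eqref{counting} is at most $\lceil d/\ell\rceil \leqslant 2d^2/\ell^2$. Hence
\begin{align*}
 \int_0^hF_y(t)\dd y \leqslant (2\pi^2h^2 +2\ell^{-2})M(t).
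\end{align*}
Choose $k$ with $q_k \leqslant \ell <q_{k+1}$. Then $q_k \leqslant 1/h$, and \eqref{continued fractions} gives $h >1/(2q_{k+1})$. Thus $\ell^{-1} \leqslant 2hq_{k+1}/q_k \leqslant 2h\mathcal A(1/h)$, which proves \eqref{Hardy}.
\end{proof}

For the estimate from below let $\mu_x$ be the spectral measure of $J_x^{(0)}$ and the vector $\delta_1$, and put $m_x(z) :=\int(E -z)^{-1}\dd\mu_x(E)$.

\begin{lem}\label{l: transmission}
With $b :=2\sin\pi x$ and $z :=E +\ii/T$ we have
\begin{align}\label{transmission}
 \langle F_x\rangle(T) =\frac{Tb^2}\pi\int_{\mathbb R}\frac{\Im m_x(z)\,\Im m_{-x}(z)}{|1 -b^2m_x(z)m_{-x}(z)|^2}\dd E.
\end{align}
\end{lem}

\begin{proof}
The mirror symmetry $b_{-n}(x) =-b_n(-x)$ shows that the spectral measure of $J_x^{(0)}$ and $\delta_0$ is $\mu_{-x}$. Let $G :=(J_x -z)^{-1}$ and $G_0 :=(J_x^{(0)} -z)^{-1}$. For $\psi =\Pi_+\psi$ the resolvent identity gives
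\begin{align*}
 \Pi_-G\psi =-b\langle\delta_1, G\psi\rangle G_0\delta_0, \qquad \langle\delta_1, G\psi\rangle =\langle\delta_1, G_0\psi\rangle -bm_x\langle\delta_0, G\psi\rangle.
\end{align*}
Therefore
\begin{align*}
 \Pi_-G\Pi_+ =-\frac{b}{1 -b^2m_xm_{-x}}\langle G_0^*\delta_1, \cdot\,\rangle G_0\delta_0.
\end{align*}
It remains to use $\|G_0\delta_0\|^2 =T\Im m_{-x}$, $\|G_0^*\delta_1\|^2 =T\Im m_x$, and Plancherel's identity $\langle F_x\rangle(T) =(\pi T)^{-1}\int\|\Pi_-G\Pi_+\|_\HS^2\dd E$.
\end{proof}

We have to show that $\mu_x$ and $\mu_{-x}$ overlap on the scale $1/T$, and we do so by comparing both with $\mu_0$. The tool is the following lemma. It adapts the Rosenblum--Pearson argument of trace class scattering theory (Section XI.3 of \cite{ReedSimonIII}) to finite times; its first step is the estimate of \cite{Strichartz, Last1996}.

\begin{lem}\label{l: stability}
Let $A$ and $B$ be bounded self-adjoint operators, $\Pi$ an orthogonal projection, $T \geqslant 2$ and $\sigma, L >0$. Assume that
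\begin{align}\label{hypothesis}
 \big\|\ee^{\ii tB}\Pi -\Pi\ee^{\ii tA}\big\|_\HS^2 \leqslant \sigma t \quad\text{for }0 \leqslant t \leqslant T.
\end{align}
Let $\|\xi\| \leqslant 1$. Assume that the spectral measure $\mu$ of $A$ and $\xi$ is supported in a compact set $Z$ and satisfies $\mu(I) \leqslant L/T$ for all intervals $I$ of length $1/T$. Then there is a vector $\zeta$ with
\begin{align}\label{stability}
 \|\zeta\| \leqslant \|\xi\|, \qquad \|\zeta -\Pi\xi\| \leqslant C\sigma^{1/2}(1 +L^{1/2}\ln T),
\end{align}
whose spectral measure for $B$ is supported in $Z +[-1/T, 1/T]$.
\end{lem}

\begin{proof}
For any vector $\varphi$ we can write $\langle\varphi, \ee^{\ii rA}\xi\rangle =\int\ee^{\ii rE}g(E)\dd\mu(E)$ with $\|g\|_{\mathsf L^2(\mu)} \leqslant \|\varphi\|$. We majorise the indicator function of $[s, s +T]$ by $\ee^{1 -(r-s)^2/T^2}$ and apply the Schur test. This gives
\begin{align*}
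 \int_s^{s+T}\big|\langle\varphi, \ee^{\ii rA}\xi\rangle\big|^2\dd r &\leqslant CT\iint|g(E)g(E')|\ee^{-T^2(E -E')^2/4}\dd\mu(E)\dd\mu(E')\\ &\leqslant CL\|\varphi\|^2.
\end{align*}
For $K\in\mathfrak S^2$ we sum this over $\varphi :=K^*e_j$, where $(e_j)$ is an orthonormal basis, and obtain $\int_s^{s+T}\|K\ee^{\ii rA}\xi\|^2\dd r \leqslant CL\|K\|_\HS^2$.

Put $v(r) :=\ee^{-\ii rB}\Pi\ee^{\ii rA}\xi$. Then $\|v(r +t) -v(r)\| =\|(\ee^{\ii tB}\Pi -\Pi\ee^{\ii tA})\ee^{\ii rA}\xi\|$. By \eqref{hypothesis}, for all $s\in\mathbb R$ and $0 \leqslant t \leqslant T$,
\begin{align}\label{increments}
 \|v(s +t) -v(s)\|^2 \leqslant \sigma t, \qquad \int_s^{s+T}\|v(r +t) -v(r)\|^2\dd r \leqslant CL\sigma t.
\end{align}
Consider the averages $v_t(s) :=t^{-1}\int_s^{s+t}v(r)\dd r$. For $0 <t \leqslant T$ the second estimate in \eqref{increments} and the Schwarz inequality give
\begin{align*}
 \|v_{2t}(s) -v_t(s)\| \leqslant C(L\sigma)^{1/2}, \qquad \|v_T(s +t) -v_T(s)\| \leqslant C(L\sigma)^{1/2}.
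\end{align*}
For $t \leqslant 1$ the first estimate gives $\|v_t(s) -v(s)\| \leqslant \sigma^{1/2}$. Let $\varepsilon :=\sigma^{1/2}(1 +L^{1/2}\ln T)$. Summing over $t =T/2, T/4, \dots$ until $t \leqslant 1$ we get $\|v_T(s) -v(s)\| \leqslant C\varepsilon$ for all $s$. Consequently,
\begin{align*}
 \|v(s) -v(0)\| \leqslant C\varepsilon(1 +|s|/T) \quad\text{for all }s\in\mathbb R.
\end{align*}

Fix a probability density $\rho$ of Schwartz class such that $\widehat\rho(E) :=\int\rho(s)\ee^{-\ii sE}\dd s$ is supported in $[-1, 1]$. Then $\zeta :=\int\rho(s)v(Ts)\dd s$ satisfies \eqref{stability}. Let the supports of $f_1, f_2\in\mathsf C_0^\infty(\mathbb R)$ be at a distance greater than $1/T$. Then
\begin{align*}
 \int\rho(s)f_1(B)\ee^{-\ii TsB}\Pi\ee^{\ii TsA}f_2(A)\dd s =0.
\end{align*}
Indeed, by Fourier inversion the left hand side is the integral of $\ee^{\ii uB}\Pi\ee^{\ii u'A}$ against the Fourier transform of $f_1(E)f_2(E')\widehat\rho\big(T(E -E')\big)$, and this function vanishes identically. Taking $f_2 =1$ on $Z$ we obtain the claim about the support.
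\end{proof}

\begin{proof}[Proof of Theorem \ref{t: lower}]
Write $\mathcal A :=\mathcal A(T^2) \geqslant 1$ and $\Lambda :=\ln T$.

\emph{Step 1: Choice of the scale.} At most $10T$ of the intervals $I =[j/T, (j+1)/T)$, $j\in\mathbb Z$, meet $[-4, 4]$. Hence those with $\mu_0(I) \leqslant 1/(20T)$ have total mass at most $1/2$. We sort the others into classes according to
\begin{align}\label{class}
 L/T <\mu_0(I) \leqslant 2L/T, \qquad L\in\{2^i/20: i =0, 1, 2, \dots\}.
\end{align}
For large $T$ at most $2\Lambda$ classes are non-empty. We fix a class $\mathcal I$ of total mass $u \geqslant 1/(4\Lambda)$ and the corresponding $L\in[1/20, T]$. Let
\begin{align}\label{h}
 h :=\frac{c_0}{L\mathcal A\Lambda^4},
\end{align}
where the absolute constant $c_0 \leqslant 1/80$ will be chosen below. Since $\mathcal A \leqslant T^{1/2}$, we have $T^{-2} \leqslant h \leqslant 1/4$ if $T_0$ is large enough.

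\emph{Step 2: Stability of the spectral weights.} Let $|x| \leqslant h$ and $\widetilde I :=\overline I +[-1/T, 1/T]$. We call $I\in\mathcal I$ bad for $x$ if $\mu_x(\widetilde I) <\mu_0(I)/4$. Let $Z_x$ be the union of the bad intervals, and let $\xi$ be the image of $\delta_1$ under the spectral projection of $J_0$ for $Z_x$. By \eqref{class} the spectral measure of $\xi$ gives mass at most $4L/T$ to any interval of length $1/T$.

Theorem \ref{t: upper} and \eqref{ballistic} imply $M(t) \leqslant C\mathcal At$ for $0 \leqslant t \leqslant T$. So by \eqref{intertwining}, hypothesis \eqref{hypothesis} holds for $A :=J_0$ and $B :=J_x^{(0)}$ with $\sigma :=Ch\mathcal A$. Lemma \ref{l: stability} provides a vector $\zeta$ with
\begin{align*}
 \|\zeta -\Pi\xi\| \leqslant C(h\mathcal AL)^{1/2}\Lambda =Cc_0^{1/2}/\Lambda.
\end{align*}
The spectral support of $\zeta$ is contained in the union of the $\widetilde I$ with bad $I$. Therefore
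\begin{align*}
 |\langle\delta_1, \zeta\rangle| \leqslant \Big(\sum_{I\text{ bad}}\mu_x(\widetilde I)\Big)^{1/2}\|\xi\| \leqslant \frac12\mu_0(Z_x).
\end{align*}
On the other hand, $\langle\delta_1, \Pi\xi\rangle =\langle\delta_1, \xi\rangle =\mu_0(Z_x)$. Thus $\mu_0(Z_x) \leqslant Cc_0^{1/2}/\Lambda$, which is at most $u/8$ for small $c_0$.

\emph{Step 3: Resonant transmission.} Let $0 <x \leqslant h$. The intervals of $\mathcal I$ which are bad neither for $x$ nor for $-x$ have mass at least $3u/4$. By \eqref{class} their total length is at least $3u/(8L)$. For $E$ in such an interval $I$ we have
\begin{align*}
 \Im m_{\pm x}(E +\ii/T) \geqslant \frac T5\mu_{\pm x}(\widetilde I) \geqslant \frac L{20}.
\end{align*}
The function $\pi^{-1}\Im m_{\pm x}(\cdot +\ii/T)$ is a probability density, and the corresponding real part is its Hilbert transform up to the sign. Kolmogorov's weak type inequality therefore gives
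\begin{align*}
 \big|\{E: |m_{\pm x}(E +\ii/T)| >1/b\}\big| \leqslant Cb \leqslant 2\pi Ch.
\end{align*}
By \eqref{h} this is at most $u/(16L)$ for small $c_0$. Hence the integrand in \eqref{transmission} is at least $(L/40)^2$ on a set of measure at least $u/(4L)$. Since $b \geqslant 4x$, we conclude that
\begin{align}\label{F from below}
 \langle F_x\rangle(T) \geqslant cTx^2L/\Lambda \quad\text{for }0 <x \leqslant h.
\end{align}

\emph{Step 4: Conclusion.} We integrate \eqref{F from below} over $x$ and compare with the time average of \eqref{Hardy}. Since $\mathcal A(1/h) \leqslant \mathcal A$, this gives
\begin{align*}
 cTh^3L/\Lambda \leqslant Ch^2\mathcal A^2\langle M\rangle(T).
\end{align*}
Inserting \eqref{h} we arrive at \eqref{lower}.
\end{proof}

\section{Proof of Theorem \ref{t: all frequencies}}

Consider the bounded measurable families $O =(O_x)$ of operators in $\ell^2(\mathbb Z)$ which have period $2$ in $x$ and satisfy $O_x(r+1, s+1) =O_{x+\alpha}(r, s)$. They form an algebra containing $J :=(J_x)$, on which
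\begin{align*}
 \mathcal T(O) :=\frac12\int_0^2O_x(0, 0)\dd x
\end{align*}
is a normalised trace. We write $\|O\|_p :=\mathcal T(|O|^p)^{1/p}$ and $O(t) :=\ee^{\ii tJ}O\ee^{-\ii tJ}$, and denote the operator norm by $\|O\|_\infty$.

Let $X$ be the position operator, $\mathcal V :=\ii[J, X]$ the velocity, and $\mathcal V_t :=t^{-1}\int_0^t\mathcal V(s)\dd s$. Since $t\mathcal V_t\delta_0 =\ee^{\ii tJ}X\ee^{-\ii tJ}\delta_0$, Lemma \ref{l: chiral} gives
\begin{align}\label{velocity}
 t^2\|\mathcal V_t\|_2^2 =2M(t).
\end{align}
In particular, $M^{1/2}$ is subadditive. Averaging $M(T) \leqslant 2M(t) +2M(T -t)$ over $t\in[0, T]$ we get
\begin{align}\label{averaging}
 M(T) \leqslant \frac4T\int_0^TM(t)\dd t \leqslant 2\ee^2\langle M\rangle(T).
\end{align}

\begin{lem}\label{l: almost conserved}
Let $q :=q_k$ and $q' :=q_{k+1}$. There is a family $S$ with $\mathcal T(\mathcal VS) =-1$ and
\begin{align*}
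 \|S\|_2 &=q, & \|S\|_\infty &\leqslant Cq\ln(2q),\\
 \|[J, S]\|_2 &\leqslant Cq^{1/2}/q', & \|[J, S]\|_1 &\leqslant C\ln(2q)/q'.
\end{align*}
\end{lem}

\begin{proof}
Let
\begin{align*}
 \kappa(y) :=\sum_{j =0}^{q-1}\ee^{\pi\ii(2j+1)y} =\frac{\ee^{2\pi\ii qy} -1}{2\ii\sin\pi y}, \qquad \kappa_n :=\kappa(x +n\alpha).
\end{align*}
We have $|\kappa(y)| \leqslant \min\{q, 1/(2\dist y)\}$, $\int_0^1|\kappa|^2 =q$ and $\int_0^1|\kappa| \leqslant C\ln(2q)$. Define
\begin{align*}
 S_x(n +1 +m, n -m) :=(-1)^m\kappa_n \quad\text{for }n\in\mathbb Z,\ 0 \leqslant m <q,
\end{align*}
and let all other matrix elements vanish. Then $\|S\|_2^2 =q^2$. Since $\mathcal V_x(0, 1) =\ii b_0$,
\begin{align*}
 \mathcal T(\mathcal VS) =\frac12\int_0^2\ii b_0\kappa_0\dd x =\frac12\int_0^2(\ee^{2\pi\ii qx} -1)\dd x =-1.
\end{align*}
The sum of the moduli in any row or column of $S_x$ is the sum of $|\kappa|$ over $q$ consecutive points of an orbit. By \eqref{continued fractions} these points are $1/(2q)$-separated in $\mathbb T$, so the sum is at most $Cq\ln(2q)$. The Schur test gives the bound on $\|S\|_\infty$.

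The only matrix elements of $[J, S]$ which can be non-zero are
\begin{align*}
 R_m(n) :=[J_x, S_x](n +m, n -m), \qquad 0 \leqslant m \leqslant q.
\end{align*}
Put
\begin{align*}
 g_n :=b_n\kappa_n -b_{n-1}\kappa_{n-1} =-\ii(1 -\ee^{-2\pi\ii q\alpha})\ee^{2\pi\ii q(x +n\alpha)},
\end{align*}
so that $|g_n| \leqslant 2\pi/q'$. Then $R_0(n) =g_n$. For $0 <m <q$ the identity $b_{n+m} +b_{n-m} =2\cos(\pi\alpha m)b_n$ gives
\begin{align*}
 R_m(n) &=(-1)^m\big((b_{n+m} +b_{n-m})\kappa_n -(b_{n-1+m} +b_{n-1-m})\kappa_{n-1}\big)\\ &=(-1)^m2\cos(\pi\alpha m)g_n.
\end{align*}
Note that $g_n =\ee^{2\pi\ii q\alpha m}g_{n-m}$. Hence the part of $[J, S]$ with $m <q$ is the product of $P(\mathsf U^2)$ and the diagonal operator $(g_n)$, where $\mathsf U\delta_n :=\delta_{n+1}$ and
\begin{align*}
 P(z) :=-1 +\sum_\pm\sum_{m =0}^{q-1}\big(-\ee^{2\pi\ii q\alpha \pm\pi\ii\alpha}z\big)^m.
\end{align*}
The norm $\|P(\mathsf U^2)\|_p$ is the $\mathsf L^p$-norm of $P$ on the unit circle with normalised measure. By the usual bounds on the Dirichlet kernel it is at most $C\ln(2q)$ for $p =1$ and at most $Cq^{1/2}$ for $p =2$.

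The remaining part of $[J, S]$ is a weighted shift with the weights
\begin{align*}
 R_q(n) =(-1)^{q-1}(b_{n-1+q}\kappa_{n-1} -b_{n-q}\kappa_n).
\end{align*}
Since $|b_{n \pm q} -(-1)^{p_k}b_n| \leqslant 2\pi/q'$, we have $|R_q(n)| \leqslant 2\pi(1 +|\kappa_{n-1}| +|\kappa_n|)/q'$. The $p$-norm of a weighted shift is the $\mathsf L^p$-norm of its weight as a function of $x$. So the integrals of $|\kappa|$ and $|\kappa|^2$ give the required bounds for this part as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: all frequencies}, part a)]
Let $K$ be the left hand side of \eqref{large quotient} and $T :=qq'$. By \eqref{velocity} we have $\|\mathcal V_t\|_2^2 \leqslant 2K/t$ for $0 <t \leqslant T$. Lemma \ref{l: almost conserved} gives
\begin{align*}
 \|S(t) -S\|_2^2 \leqslant 2\|S\|_\infty|t|\,\|[J, S]\|_1 \leqslant C|t|\varepsilon^2, \qquad \varepsilon :=(q/q')^{1/2}\ln(2q).
\end{align*}
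Since $\mathcal V_{2t} =\big(\mathcal V_t +\mathcal V_t(t)\big)/2$, we obtain for $0 <t \leqslant T$
\begin{align*}
 \big|\mathcal T\big((\mathcal V_t -\mathcal V_{2t})S\big)\big| =\frac12\big|\mathcal T\big(\mathcal V_t(S -S(-t))\big)\big| \leqslant CK^{1/2}\varepsilon.
\end{align*}
Similarly, $\|\mathcal V\|_2 =2$ implies $\big|\mathcal T\big((\mathcal V -\mathcal V_t)S\big)\big| \leqslant C\varepsilon$ for $t \leqslant 1$. Finally,
\begin{align*}
 |\mathcal T(\mathcal V_TS)| \leqslant q(2K/T)^{1/2} \leqslant CK^{1/2}\varepsilon.
\end{align*}
We telescope over $t =T/2, T/4, \dots$ until $t \leqslant 1$ and arrive at
\begin{align*}
 1 =|\mathcal T(\mathcal VS)| \leqslant CK^{1/2}\varepsilon\ln(2q').
\end{align*}
This implies \eqref{large quotient}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: all frequencies}, part b)]
The family $Y :=T^{-1}\int_0^Tt\mathcal V_t\dd t$ satisfies $\ii[J, Y] =\mathcal V_T -\mathcal V$. By \eqref{velocity} and \eqref{averaging}, both $\|Y\|_2$ and $T\|\mathcal V_T\|_2$ are at most $C\langle M\rangle(T)^{1/2}$. Hence for every $k$ Lemma \ref{l: almost conserved} gives
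\begin{align*}
 1 \leqslant \|\mathcal V_T\|_2\|S\|_2 +\|Y\|_2\|[J, S]\|_2 \leqslant C\langle M\rangle(T)^{1/2}\bigg(\frac{q_k}T +\frac{q_k^{1/2}}{q_{k+1}}\bigg).
\end{align*}
If $q_k \leqslant T^{2/3} <q_{k+1}$, the last factor is at most $2T^{-1/3}$.
\end{proof}

\section{Proof of Theorem \ref{t: exponents}}

\begin{proof}[Proof of Theorem \ref{t: exponents}]
The bound $\beta^- \geqslant 1/3$ is Theorem \ref{t: all frequencies}, part b), and $\beta^+ \leqslant 1$ follows from \eqref{ballistic}.

Let $\tau <\tau' <\infty$, so that $q_{k+1} \leqslant C_{\alpha, \tau'}q_k^{\tau'}$ for all $k$. Then each term of the sum in \eqref{upper} is at most $C_{\alpha, \tau'}t^{1 -1/\tau'}$. The number of $k$ with $q_k \leqslant s$ is at most $C\ln(2s)$. Taking the time average and letting $\tau'\to\tau$ we obtain $\beta^+ \leqslant 1 -1/(2\tau)$.

If $\tau =1$, the same observations give $\mathcal A(s) =s^{o(1)}$, and Theorem \ref{t: lower} yields $\beta^- \geqslant 1/2$. If the quotients $q_{k+1}/q_k$ are bounded, then $\mathcal A(s) \leqslant C_\alpha\ln(2s)$, and \eqref{bounded type} follows from \eqref{upper} and \eqref{lower}.

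Now let $1 <\tau \leqslant \infty$ and $\gamma :=(\tau -1)/(\tau +1)$, where $\gamma :=1$ for $\tau =\infty$. Along a subsequence we have $q_{k+1}/q_k =(q_kq_{k+1})^{\gamma +o(1)}$. By \eqref{large quotient} there are $t_k \leqslant q_kq_{k+1}$ with
\begin{align*}
 M(t_k)/t_k \geqslant (q_kq_{k+1})^{\gamma -o(1)}.
\end{align*}
Estimate \eqref{ballistic} forces $t_k\to\infty$, and $M(t_k) \geqslant t_k^{1 +\gamma -o(1)}$. By \eqref{averaging} we conclude that $\beta^+ \geqslant (1 +\gamma)/2$. This number equals $\tau/(\tau +1)$ for finite $\tau$ and $1$ for $\tau =\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c: phases}]
By Markov's inequality and the Borel--Cantelli lemma, almost every $\theta$ satisfies $\langle M_\theta\rangle(2^j) \leqslant j^2\langle M\rangle(2^j)$ for all large $j$. Moreover, $\langle M_\theta\rangle(T) \leqslant 2\langle M_\theta\rangle(2^j)$ for $2^{j-1} \leqslant T \leqslant 2^j$. This proves part 1.

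The Hofstadter Hamiltonian is $U +U^* +V +V^*$, where $U$ and $V$ are the magnetic hopping operators in the two coordinate directions of $\mathbb Z^2$. By \eqref{expansion} the probability of the displacement $(j, k)$ at time $t$ is $|c_{jk}(-t)|^2$. Part 2 now follows from \eqref{rotation}.
\end{proof}

\end{document}
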